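\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}

\def\<{\langle}
\def\>{\rangle}
\def\Rm{{\rm Rm}}
\def\Ric{{\rm Ric}}
\def\Vol{{\rm Vol}}
\def\Ca{\mathcal{C}}
\def\Di{\mathcal{D}}
\def\ddb{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title{Curvature Bound for Non-Collapsed Calabi Flows over K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and setup}

Let $X$ be a closed K\"ahler surface. This note is about the Calabi flow
$$\frac{\partial\omega_t}{\partial t}=\ddb R,\qquad t\in[0,T),$$
starting from an arbitrary K\"ahler metric $\omega_0$. Here $R$ is the Riemannian scalar curvature and $T\leqslant\infty$ is the maximal existence time. The Sobolev constant $C_S(\omega)$ is the least number for which
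$$\|w\|_{L^4}^2\leqslant C_S(\omega)\bigl(\|\nabla w\|_{L^2}^2+\|w\|_{L^2}^2\bigr)$$
holds for all functions $w$. We show that the flow can only become singular by collapsing.

\begin{theo}\label{t1}
If $T<\infty$, then $C_S(\omega_t)\to\infty$ as $t\to T$.
\end{theo}

\begin{theo}\label{t2}
Suppose that $[\omega_0]$ contains an extremal metric $\omega_E$ and that $\liminf_{t\to T}C_S(\omega_t)<\infty$. Then $T=\infty$, and $\sigma_t^*\omega_t\to\omega_E$ smoothly for suitable $\sigma_t\in{\rm Aut}_0(X)$. If $\omega_E$ has constant scalar curvature (cscK), then $\omega_t$ itself converges smoothly to a cscK metric.
\end{theo}

The next statement has hypotheses on the initial metric only. Write $\Ca(\omega)=\int_X(R-\bar R)^2dV$ for the Calabi energy, $\bar R$ being the average of $R$.

\begin{theo}\label{t3}
In each of the following cases $T=\infty$ and $\sup_tC_S(\omega_t)<\infty$.

(1) The class $[\omega_0]$ contains a cscK metric, $C_S(\omega_0)\leqslant S$ and $\Ca(\omega_0)\leqslant\eta$, where $\eta>0$ depends only on $X$, the class and $S$.

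(2) One has $c_1\cdot[\omega_0]>0$ and, at $t=0$,
\begin{equation}\label{threshold}
\int_XR^2dV<32\pi^2\Bigl(c_1^2+\frac{(c_1\cdot[\omega_0])^2}{3[\omega_0]^2}\Bigr).
\end{equation}
\end{theo}

For example, take any K\"ahler-Einstein del Pezzo surface and any $\omega_0\in 2\pi c_1$ for which $\int R^2dV$ is less than $4/3$ of its minimum. Then the flow exists forever and converges to a K\"ahler-Einstein metric.

Chen conjectured that $T$ is always infinite. This holds on Riemann surfaces \cite{chr}, and a counterexample on $\mathbb{CP}^{10}$ has recently been announced \cite{oai}. The flow is known to extend as long as one has a bound for the Ricci curvature \cite{ch1}, for $R$ \cite{cheng}, or for $R$ in $L^p$ with $p$ larger than the complex dimension \cite{lzz}. On a surface the flow supplies only the critical $L^2$ bound.

Chen and He \cite{ch2} raised the problem of ruling out singularities on surfaces when the Sobolev constant stays bounded. They showed that such a singularity produces a scalar-flat asymptotically locally Euclidean (ALE) bubble, and that (\ref{threshold}) bounds the Sobolev constant. They excluded the bubble for certain toric Fano surfaces with symmetric data \cite{ch2,ch3}, by energy and homology arguments of the kind used in \cite{clw}. To our knowledge the general case has remained open. Theorem \ref{t1} settles it, and needs the bound only along a sequence of times. Earlier small energy theorems, such as \cite{tw}, assume pointwise bounds on the initial metric, which Theorem \ref{t3} does not. We do not prove Chen's conjecture for all surfaces, since collapsing singularities are not excluded.

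The idea comes from Zhang's scalar curvature bound for the K\"ahler-Ricci flow \cite{zhang}, which builds on \cite{st}. There an $L^\infty$ bound for a potential is inserted in the Schwarz inequality \cite{yau}, and this controls a holomorphic map into a fixed target with no other information on the degenerating metric. We apply this to the identity map of $X$. It traps every bubble inside a coordinate ball, where no bubble can exist.

\medskip

We now fix notation and recall some known facts. Choose a reference metric $\hat\omega\in[\omega_0]$, and write metrics in the class as $\omega=\hat\omega+\ddb u$, where $u$ has zero Aubin-Yau energy. The flow becomes $\partial_tu=R-\bar R$. The trace of a form $\alpha$ is $\<\omega,\alpha\>$, and $\Delta=\<\omega,\ddb\,\cdot\>$. Constants may change from line to line and may depend on $(X,\hat\omega)$, unless they are called universal.

Let $\nabla\nabla R$ be the $(2,0)$ part of the Hessian of $R$. It vanishes exactly for extremal metrics. By \cite{cal} and the Chern-Weil formulas,
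\begin{equation}\label{energy}
\frac{d}{dt}\Ca(\omega_t)=-c\int_X|\nabla\nabla R|^2dV,\qquad \int_X|\Rm|^2dV\leqslant C(1+\Ca),
\end{equation}
with $c>0$ universal. By Streets \cite{s1}, if $|\Rm|\leqslant K$ over $[t-s,t]$, then at time $t$
\begin{equation}\label{shi}
|\nabla^k\Rm|\leqslant C_k\,(K+s^{-1/2})^{1+k/2}
\end{equation}
with universal $C_k$.

Two results of \cite{ch1} will be used. First, the curvature is unbounded if $T<\infty$. Second, metrics with $u$ and $\Ric$ bounded are uniformly equivalent to $\hat\omega$ and have $u$ bounded in $C^{3,\alpha}$. If all $|\nabla^k\Rm|$ are bounded too, elliptic regularity then bounds $u$ in $C^\infty$.

Let $d$ be the Mabuchi distance, defined by the norm $(\int\dot u^2dV)^{1/2}$. The group ${\rm Aut}_0(X)$ acts by isometries. Set
$$m(\omega)=\int_X|u|\,(\hat\omega^2+\omega^2),\qquad \Di(\omega)=\inf_{\sigma\in{\rm Aut}_0(X)}d(\hat\omega,\sigma^*\omega).$$
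Darvas \cite{dar} proved that
\begin{equation}\label{darvas}
C^{-1}m(\omega)\leqslant d(\hat\omega,\omega)\leqslant C\|u\|_{L^\infty}.
\end{equation}
The speed of the flow is $\Ca^{1/2}$, which does not increase. Hence
\begin{equation}\label{speed}
\Di(\omega_t)\leqslant\Di(\omega_0)+t\,\Ca(\omega_0)^{1/2}.
\end{equation}
The distance between two Calabi flows does not increase either \cite{cc}, and an extremal metric flows by automorphisms. So if $\hat\omega$ is extremal, $\Di(\omega_t)$ is non-increasing.

\section{Case of interest}

Call a metric $\omega\in[\hat\omega]$ \emph{$(S,E,D)$-controlled} if
$$C_S(\omega)\leqslant S,\qquad \Ca(\omega)\leqslant E,\qquad \Di(\omega)\leqslant D.$$
Over a finite time interval the last two conditions come for free, by (\ref{energy}) and (\ref{speed}). The first one gives, as is well known, $\Vol\,B(x,r)\geqslant\kappa(S)r^4$ for $r\leqslant1$.

It also gives a bound for the potential. We have
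\begin{equation}\label{lapu}
\Delta u=2-\phi,\qquad \phi:=\<\omega,\hat\omega\>>0.
\end{equation}
So $w=1+\sup u-u\geqslant1$ satisfies $\Delta w\geqslant-2w$, and Moser iteration yields $\sup w\leqslant C(S)\int_Xw\,\omega^2$. Since $u$ is $\hat\omega$-plurisubharmonic, $|\sup u|\leqslant C+C\int_X|u|\,\hat\omega^2$. Therefore
\begin{equation}\label{c0}
\|u\|_{L^\infty}\leqslant C(S)\,\bigl(1+m(\omega)\bigr).
\end{equation}
By (\ref{darvas}), \emph{after pulling back by an automorphism, a controlled metric has $|u|\leqslant C(S,D)$.}

Blow-ups of controlled metrics lead to complete non-compact K\"ahler surfaces $B$ with
\begin{equation}\label{bubble}
\int_B|\Rm|^2dV<\infty,\qquad \|w\|_{L^4}^2\leqslant S\|\nabla w\|_{L^2}^2\quad\text{for all }w\in C_c^\infty(B).
\end{equation}
We need three results about such surfaces.

\begin{itemize}
\item[(A)] (Chen-Weber \cite{cw}.) If $B$ is extremal and $\|\Rm\|_{L^2(B(x,r))}$ is below a threshold depending on $S$, then $|\Rm|(x)\leqslant C(S)r^{-2}\|\Rm\|_{L^2(B(x,r))}$.

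\item[(B)] (Tian-Viaclovsky \cite{tv1,tv2}; see also \cite{ch2}.) If $B$ is scalar-flat, it has finitely many ends and each is ALE of some order $\mu>0$. That is, the end is $(\mathbb{R}^4\setminus\text{ball})/\Gamma$ for a finite group $\Gamma$ acting freely, with $\partial^k(g_{ab}-\delta_{ab})=O(r^{-\mu-k})$.

\item[(C)] (Kronheimer \cite{kr}, with the decay rate supplied by \cite{bkn}.) An ALE hyperk\"ahler $4$-manifold is diffeomorphic to the minimal resolution of $\mathbb{C}^2/\Gamma$, with $\Gamma\subset SU(2)$. It is flat if $\Gamma$ is trivial, and otherwise it contains a sphere of self-intersection $-2$.
\end{itemize}

\section{Main computation}

\subsection{Schwarz estimate}

Apply the Schwarz inequality to the identity map $(X,\omega)\to(X,\hat\omega)$. If $|\Rm(\omega)|\leqslant K$, it reads
$$\Delta\log\phi\geqslant-CK-C\phi.$$
By (\ref{lapu}), for a fixed large $A$ we get
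$$\Delta(\log\phi-Au)\geqslant\phi-CK-2A.$$
Thus $\phi\leqslant C(1+K)$ at a maximum point of $\log\phi-Au$, and everywhere
\begin{equation}\label{schwarz}
\<\omega,\hat\omega\>\leqslant C(1+K)\,e^{A\,{\rm osc}\,u}.
\end{equation}
The dependence on $K$ is linear. So when $u$ is bounded and $\omega$ is rescaled to have curvature of size one, the identity map is uniformly Lipschitz.

\subsection{Exclusion of bubbles}

\begin{prop}\label{nobubble}
Fix $S,E,D$. There is no sequence of $(S,E,D)$-controlled metrics $\omega_i$ and numbers $Q_i\to\infty$ such that
$$\max_X|\Rm|\geqslant\frac{Q_i}{2},\qquad |\nabla^k\Rm|\leqslant C_kQ_i^{1+k/2}\ \ (k\geqslant0),\qquad Q_i^{-2}\int_X|\nabla\nabla R|^2dV\to0,$$
with $C_k$ independent of $i$.
\end{prop}

\begin{proof}
Suppose there is one. After applying automorphisms, $|u_i|\leqslant C$. Let $x_i$ maximize $|\Rm(\omega_i)|$. A subsequence of $(X,Q_i\omega_i,J,x_i)$ converges smoothly, in the pointed sense, to a complete K\"ahler surface $(B,\omega_B,J_B)$. This means that there are an exhaustion $U_i$ of $B$ and embeddings $f_i:U_i\to X$ with
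$$f_i^*(Q_i\omega_i)\to\omega_B,\qquad f_i^*J\to J_B.$$
The limit is non-compact, because the rescaled volumes tend to infinity. It is not flat, all derivatives of its curvature are bounded, and it satisfies (\ref{bubble}). The integral $\int|\nabla\nabla R|^2dV$ for $Q_i\omega_i$ is $Q_i^{-2}$ times the one for $\omega_i$, so $B$ is extremal.

\medskip
\emph{Step 1: $B$ is scalar-flat and ALE.} This step is due to Chen and He \cite{ch2}, and we include a short argument. By (A), $|\Rm|=o(s^{-2})$ at distance $s$ from any fixed point. Interpolation with the bound for $\nabla^2R$ shows that the Killing field $V=J_B\nabla R$ is $O(s^{-1})$.

Take any $p\in B$ and a geodesic ray from $p$. Along the ray $V$ is a Jacobi field, so for large $s_0$ we have $|V''|\leqslant s^{-2}|V|$ on $[s_0,\infty)$. Let $M=\sup_{s\geqslant s_0}s|V(s)|<\infty$. In a parallel frame $V'$ has a limit, which is zero since $V\to0$. Hence
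$$|V(s)|\leqslant\int_s^\infty(s'-s)\,M\,s'^{-3}\,ds'=\frac{M}{2s}\qquad(s\geqslant s_0).$$
So $M=0$, and the Jacobi field vanishes on the whole ray. In particular $V(p)=0$. Thus $R$ is constant, and it is zero because it decays. Now (B) applies.

\medskip
\emph{Step 2: the maps $f_i$ converge.} By (\ref{schwarz}),
$$f_i^*\hat\omega\leqslant C\,f_i^*(Q_i\omega_i).$$
So the maps $f_i:U_i\to(X,\hat\omega)$ are uniformly Lipschitz on compact sets. They are holomorphic for $f_i^*J$. By elliptic regularity, a subsequence converges smoothly on compact sets to a holomorphic map $f:B\to X$. Put
$$\theta=f^*\hat\omega\geqslant0,\qquad \psi=\<\omega_B,\theta\>.$$
The functions $v_i=-u_i\circ f_i$ are uniformly bounded. By (\ref{lapu}), their Laplacians in the rescaled metrics are $\<f_i^*(Q_i\omega_i),f_i^*\hat\omega\>-2/Q_i$. So they subconverge to a bounded function $v$ on $B$ with $\Delta v=\psi\geqslant0$.

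\medskip
\emph{Step 3: $f$ is constant.} The minimal positive Green function $G$ of $B$, with a fixed pole, is at least $cr^{-2}$ on each ALE end. Green's formula on an exhaustion gives $\int_BG\psi\,dV\leqslant C\,{\rm osc}\,v<\infty$. Therefore
\begin{equation}\label{annulus}
L^{-2}\int_{\{L\leqslant r\leqslant2L\}}\psi\,dV\to0\qquad\text{as }L\to\infty.
\end{equation}

Since $J_B$ is parallel, in the coordinates of each end we have $J_B-J_0=O(r^{-\mu})$ and $\partial J_B=O(r^{-\mu-1})$, for a constant orthogonal complex structure $J_0$. Fix $0<2\delta<\mu$. With respect to $J_0$, the complex Hessian of $\log r^2+r^{-2\delta}$ is at least $cr^{-2-2\delta}$ for large $r$. Replacing $J_0$ by $J_B$ changes it by $O(r^{-2-\mu})$. So this function is strictly plurisubharmonic far out in each end. Composing with a convex non-decreasing function, we obtain a smooth plurisubharmonic function $\rho$ on $B$ which is strictly plurisubharmonic near infinity and has $|\nabla\rho|=O(r^{-1})$.

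Let $\chi_L\geqslant0$ be a cut-off function equal to $1$ inside $\{r=L\}$ and to $0$ outside $\{r=2L\}$, with $|\nabla\chi_L|\leqslant C/L$. As $\theta$ is closed and non-negative,
$$0\leqslant\int_B\chi_L\,\ddb\rho\wedge\theta=-\int_B\sqrt{-1}\,\partial\chi_L\wedge\bar\partial\rho\wedge\theta\leqslant\frac{C}{L^2}\int_{\{L\leqslant r\leqslant2L\}}\psi\,dV.$$
By (\ref{annulus}), $\ddb\rho\wedge\theta\equiv0$. Hence $\theta=0$ near infinity, and the holomorphic map $f$ is constant.

\medskip
\emph{Step 4: $B$ is flat.} Let $B_0\subset B$ be a compact domain onto which $B$ deformation retracts. By Step 3, for large $i$ the map $f_i$ embeds $B_0$ in a coordinate ball of $X$. Also $f_i^*J$ is homotopic to $J_B$ over $B_0$. Consequently
\begin{equation}\label{top}
c_1(B)=0\ \text{ in }H^2(B,\mathbb{Z}),\qquad\text{and the intersection form of $B$ is zero.}
\end{equation}

In particular the Ricci form is exact. On each end it is $O(r^{-2-\mu})$, so radial integration from infinity gives a primitive of size $O(r^{-1-\mu})$. The ends have no first real cohomology, so there is a global primitive $\alpha$ with this decay. Since $R=0$, the Ricci form is anti-self-dual, and
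$$\int_B|\Ric|^2dV=-C\int_B\Ric\wedge\Ric=-C\lim_{L\to\infty}\int_{\{r=L\}}\alpha\wedge\Ric=0,$$
the boundary term being $O(L^{-2\mu})$.

Thus $B$ is Ricci-flat with Euclidean volume growth. It has one end by the splitting theorem, and $\pi_1(B)$ is finite \cite{li}. The canonical bundle is flat and is given by a character of the finite group $H_1(B,\mathbb{Z})$. Such a character is determined by its integral Chern class, so it is trivial by (\ref{top}). Hence $B$ is hyperk\"ahler. By (C) and the second part of (\ref{top}), $B$ is flat. This is a contradiction.
\end{proof}

\subsection{Curvature estimate}

Write $Q(t)=\max_X|\Rm(\omega_t)|$.

\begin{prop}\label{curv}
Given $S,E,D$ and $a\in(0,1]$, there are $\epsilon>0$ and $Q_0\geqslant1$ with the following property. Suppose that a Calabi flow is $(S,E,D)$-controlled over $[0,t]$, and that $\Ca(\omega_0)-\Ca(\omega_t)<N\epsilon$ for an integer $N\geqslant1$. Then
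$$Q(t)<2^{N-1}\max\bigl(Q_0,\sqrt{3a/t}\,\bigr).$$
In particular $Q(t)\leqslant C(S,E,D)(1+t^{-1/2})$.
\end{prop}

\begin{proof}
Call a time $\tau$ \emph{dominant} if $I_\tau=[\tau-aQ(\tau)^{-2},\tau]$ lies in $[0,t]$ and $Q\leqslant2Q(\tau)$ on $I_\tau$. By (\ref{shi}), on the later half of $I_\tau$ we have $|\nabla^k\Rm|\leqslant C(k,a)Q(\tau)^{1+k/2}$. The evolution equation of the curvature then gives $|\partial_t|\Rm|^2|\leqslant C(a)Q(\tau)^4$ there. So there is $b=b(a)\in(0,a/2]$ such that
\begin{equation}\label{half}
Q\geqslant Q(\tau)/2\quad\text{on }\ I'_\tau=[\tau-bQ(\tau)^{-2},\tau].
\end{equation}

We claim that for suitable $\epsilon$ and $Q_0$, the energy drops by at least $\epsilon$ across $I'_\tau$ whenever $\tau$ is dominant and $Q(\tau)\geqslant Q_0$. If not, there are controlled flows and dominant times $\tau_i$ with $Q_i=Q(\tau_i)\to\infty$ for which the drop tends to zero. By (\ref{energy}), we can pick a time in $I'_{\tau_i}$ at which $Q_i^{-2}\int|\nabla\nabla R|^2dV\to0$. The metrics at these times contradict Proposition \ref{nobubble}.

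Next, suppose that $Q(s)\geqslant q$ and $2aq^{-2}\leqslant s\leqslant t$. If $s$ is not dominant, move to a time in $I_s$ at which $Q$ is more than twice as large, and repeat. The process stops because $Q$ is bounded on $[0,t]$. Summing a geometric series, we find a dominant $\tau$ with
$$Q(\tau)\geqslant q,\qquad I_\tau\subset[s-2aq^{-2},s].$$

Now assume that $Q(t)\geqslant q_0:=2^{N-1}\max(Q_0,\sqrt{3a/t})$, and set $q_k=2^{-k}q_0$ and $s_0=t$. Given $s_k$ with $Q(s_k)\geqslant q_k$, choose $\tau_k$ as above and let $s_{k+1}$ be the left endpoint of $I'_{\tau_k}$. Then $Q(s_{k+1})\geqslant q_{k+1}$ by (\ref{half}). This can be done for $k=0,\dots,N-1$, since
$$\sum_{k=0}^{N-1}2aq_k^{-2}\leqslant\frac83\,a\,q_{N-1}^{-2}<t.$$
The $N$ intervals $I'_{\tau_k}$ have disjoint interiors, and each costs energy at least $\epsilon$. This contradicts the hypothesis. For the last assertion take $a=1$ and $N>E/\epsilon$.
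\end{proof}

\subsection{Sobolev estimate}

We now show that the Sobolev constant cannot grow much unless a definite amount of energy is spent. We use the energy drop to control the change of the metric in an averaged sense, as Streets does for the $L^2$ curvature flow \cite{s2}.

\begin{prop}\label{sob}
There is a universal $C_0\geqslant1$ with the following property. Given $S,E,D$, there are $\eta,t_*\in(0,1]$ such that
$$C_S(\omega_t)\leqslant C_0(1+S)$$
whenever $\omega_0$ is $(S,E,D)$-controlled, $t\leqslant t_*$, $t<T$ and $\Ca(\omega_0)-\Ca(\omega_t)\leqslant\eta$.
\end{prop}

\begin{proof}
In this proof $C$ is universal, and $C_0$ is fixed at the end. Put $S'=2C_0(1+S)$. Since $C_S(\omega_t)$ is continuous in $t$, it is enough to prove the conclusion assuming $C_S\leqslant S'$ over $[0,t]$. By (\ref{speed}), the flow is then $(S',E,D+\sqrt E)$-controlled there.

Let $a\leqslant1/3$ be small, depending only on $S'$. Take $\epsilon$ and $Q_0$ from Proposition \ref{curv}, and set $\eta=\min(1,\epsilon/2)$ and $t_*=3a/Q_0^2$. The case $N=1$ gives
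$$Q(s)\leqslant\sqrt{3a/s}\qquad(0<s\leqslant t).$$
By (\ref{shi}), $|\nabla^4\Rm|\leqslant Cs^{-3/2}$ at time $s$. Interpolation gives $|\nabla^2\Rm|\leqslant Ca^{1/4}/s$.

Pull the flow back by the diffeomorphisms generated by $-\frac12\nabla R$, and call the resulting Riemannian metrics $g_s$. The symplectic form, and hence the volume form, no longer depends on $s$. The derivative $\partial_sg$ is minus the $J$-anti-invariant part of the Hessian of $R$. So for small $a$, using (\ref{energy}),
$$|\partial_sg|\leqslant\frac1{2s},\qquad \int_0^t\!\!\int_X|\partial_sg|^2dV\,ds\leqslant C.$$
Let $\Lambda=\int_0^t|\partial_sg|\,ds$, so that $g_0\geqslant e^{-\Lambda}g_t$. For $0<s\leqslant t$, the inequalities of Chebyshev and Cauchy-Schwarz give
$$\Vol\Bigl\{\Lambda>1+\frac12\log\frac ts\Bigr\}\leqslant\Vol\Bigl\{\int_0^s|\partial_{s'}g|\,ds'>1\Bigr\}\leqslant Cs.$$
In other words, $\Vol\{e^\Lambda>e\lambda\}\leqslant Ct\lambda^{-2}$ for $\lambda\geqslant1$. Integrating in $\lambda$, we get for every measurable set $U$
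\begin{equation}\label{distort}
\int_Ue^\Lambda\,dV\leqslant e\,\Vol(U)+Ct.
\end{equation}

Set $\ell=(t/3a)^{1/4}\leqslant1$ and $h=t^{1/4}$. The metric $g_t$ has $|\Rm|\leqslant\ell^{-2}$, and its balls of radius $\ell$ have volume at least $\kappa(S')\ell^4$. By \cite{cgt}, its injectivity radius is at least $c(S')\ell$. So if $a$ is small, every $g_t$-ball of radius $10h$ is $2$-bi-Lipschitz to a Euclidean ball under the exponential map.

From here on, balls and unlabelled gradients refer to $g_t$. Let $\{x_j\}$ be a maximal $h/2$-separated set and $B_j=B(x_j,h)$. The balls $3B_j$ have universally bounded overlap. Choose a partition of unity $\chi_j$ subordinate to the $B_j$, with $|\nabla\chi_j|\leqslant C/h$. Given a function $w$, let $w_j$ be its mean over $B_j$ and put $\bar w=\sum_jw_j\chi_j$. Then $\|\bar w\|_{L^2}\leqslant C\|w\|_{L^2}$. The Euclidean Sobolev-Poincar\'e inequality on $3B_j$ gives
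$$\|w-\bar w\|^2_{L^4(B_j)}+h^4\sup_{B_j}|\nabla\bar w|^2\leqslant C\int_{3B_j}|\nabla w|^2dV.$$
Summing over $j$, we find $\|w-\bar w\|_{L^4}\leqslant C\|\nabla w\|_{L^2}$. Also, by (\ref{distort}) and $\Vol(B_j)\leqslant Ch^4=Ct$,
$$\int_X|\nabla\bar w|^2_{g_0}dV\leqslant\sum_j\sup_{B_j}|\nabla\bar w|^2\int_{B_j}e^\Lambda\,dV\leqslant C\int_X|\nabla w|^2dV.$$
Apply the Sobolev inequality of $g_0$ to $\bar w$, recalling that $g_0$ and $g_t$ have the same volume form. The result is
$$\|w\|_{L^4}^2\leqslant C(1+S)\bigl(\|\nabla w\|_{L^2}^2+\|w\|_{L^2}^2\bigr).$$
This last $C$ is universal, and we take it for $C_0$.
\end{proof}

Theorem \ref{t1} follows. Suppose that $T<\infty$ and that $C_S(\omega_{t_i})\leqslant S$ for some $t_i\to T$. By (\ref{energy}) and (\ref{speed}), the metrics $\omega_{t_i}$ are $(S,E,D)$-controlled for fixed $E$ and $D$. For large $i$ we have $T-t_i\leqslant t_*$, and the energy drop over $[t_i,T)$ is at most $\eta$. Proposition \ref{sob}, started at $t_i$, bounds $C_S$ up to time $T$. Proposition \ref{curv} then bounds the curvature, which is impossible for finite $T$. This proves Theorem \ref{t1}.

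\subsection{Long time estimates}

Suppose now that the class contains an extremal metric, and take $\hat\omega=\omega_E$. Then $\Di(\omega_t)$ is non-increasing. By Section 2 and \cite{ch1}, controlled metrics with uniform bounds on all $|\nabla^k\Rm|$ are precompact in $C^\infty$ modulo ${\rm Aut}_0(X)$. Extremal metrics in a class are unique modulo ${\rm Aut}_0(X)$ \cite{bb}. So we have the following.

\begin{itemize}
\item[$(*)$] If a sequence of such metrics has $\int|\nabla\nabla R|^2dV\to0$, then a subsequence converges smoothly to $\omega_E$ after pulling back by automorphisms.
\end{itemize}

\begin{prop}\label{long}
Given $S,E,D$, there is $\eta'>0$ such that if $\omega_0$ is $(S,E,D)$-controlled and the energy drop over $[0,T)$ is at most $\eta'$, then $T=\infty$ and $\sup_tC_S(\omega_t)<\infty$.
\end{prop}

\begin{proof}
Enlarge $S$ so that $S\geqslant2C_S(\omega_E)$. Take $\eta$ and $t_*$ from Proposition \ref{sob}, and let $\eta'\leqslant\eta$. That proposition and Theorem \ref{t1} give $T>t_*$ and $C_S\leqslant C_0(1+S)$ over $[0,t_*]$. By Proposition \ref{curv} and (\ref{shi}), all $|\nabla^k\Rm|$ are bounded over $[t_*/2,t_*]$ in terms of $k,S,E,D$.

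By (\ref{energy}), at some time $s\in[t_*/2,t_*]$ we have $\int|\nabla\nabla R|^2dV\leqslant C\eta'/t_*$. If $\eta'$ is small enough in terms of $S,E,D$, then $(*)$ forces $C_S(\omega_s)\leqslant2C_S(\omega_E)\leqslant S$. So $\omega_s$ is again $(S,E,D)$-controlled. We can restart at time $s$ and repeat, gaining at least $t_*/2$ each time.
\end{proof}

We turn to Theorem \ref{t2}. Theorem \ref{t1} gives $T=\infty$. Choose a late time at which $C_S$ is bounded and the remaining energy drop is small. Proposition \ref{long} shows that the whole flow is controlled. By Proposition \ref{curv} and (\ref{shi}), all $|\nabla^k\Rm|$ are bounded uniformly in time. The function $t\mapsto\int|\nabla\nabla R|^2dV$ is therefore Lipschitz. It is integrable by (\ref{energy}), so it tends to zero. Now $(*)$ gives the convergence modulo automorphisms.

If $\omega_E$ is cscK, it is a fixed point of the flow, so $d(\omega_E,\omega_t)$ is bounded. By (\ref{darvas}) and (\ref{c0}), $u$ is bounded without applying any automorphism, and so $\{\omega_t\}$ is precompact in $C^\infty$. Let $\omega_\infty$ be a limit along some $t_i\to\infty$. It is extremal, hence cscK by uniqueness. The distance $d(\omega_\infty,\omega_t)$ is non-increasing and tends to zero along $t_i$. So every limit point equals $\omega_\infty$. This proves Theorem \ref{t2}.

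\medskip

For Theorem \ref{t3}(1), let $\hat\omega$ be cscK. Let $\mathcal{M}$ be the K-energy, with $\mathcal{M}(\hat\omega)=0$. It is invariant under ${\rm Aut}_0(X)$. The properness theorem of \cite{bdl}, with the comparisons between $m$, the $L^1$ distance and the $J$-functional in \cite{dar,dr}, gives $\delta>0$ such that
$$\mathcal{M}(\omega)\geqslant\delta\inf_{\sigma\in{\rm Aut}_0(X)}m(\sigma^*\omega)-C.$$
Chen's inequality \cite{chen} says that $\mathcal{M}(\omega)\leqslant C\,d(\hat\omega,\omega)\,\Ca(\omega)^{1/2}$. Pull back $\omega_0$ so that $m(\omega_0)$ is within $1$ of the infimum. Then (\ref{darvas}) and (\ref{c0}) give
$$\delta\,m(\omega_0)-C\leqslant\mathcal{M}(\omega_0)\leqslant C(S)\,\eta^{1/2}\bigl(1+m(\omega_0)\bigr).$$
For small $\eta$ this bounds $m(\omega_0)$, and then $\Di(\omega_0)\leqslant D(S)$ by the same two inequalities. The total energy drop is at most $\Ca(\omega_0)\leqslant\eta$. So Proposition \ref{long} applies once $\eta\leqslant\min(1,\eta')$, where $\eta'$ corresponds to $(S,1,D(S))$.

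For Theorem \ref{t3}(2), we recall the argument of \cite{clw,ch2}, which goes back to Tian. Let $Y$ be the Yamabe constant of $\omega_t$, so that
\begin{equation}\label{yamabe}
Y\|w\|_{L^4}^2\leqslant\int_X\bigl(6|\nabla w|^2+Rw^2\bigr)dV\leqslant6\|\nabla w\|_{L^2}^2+\bar R\|w\|_{L^2}^2+\Ca^{1/2}\|w\|_{L^4}^2.
\end{equation}
Apply the formula for $c_1^2=2\chi+3\tau$ to a Yamabe metric. The integral $\int|W^+|^2dV$ is conformally invariant and equals $\frac1{24}\int R^2dV$ for the K\"ahler metric. This gives
$$Y^2\geqslant96\pi^2c_1^2-2\int_XR^2dV.$$
Moreover $\Ca=\int R^2dV-32\pi^2(c_1\cdot[\omega_0])^2/[\omega_0]^2$. Let $\gamma>0$ be the difference between the two sides of (\ref{threshold}). Since $\int R^2dV$ does not increase, $Y^2\geqslant\Ca+3\gamma$ for all $t$.

As $\bar R>0$, H\"older's inequality gives $Y\geqslant-\Ca^{1/2}$. Hence $Y\geqslant(\Ca+3\gamma)^{1/2}$, and $Y-\Ca^{1/2}$ has a positive lower bound independent of $t$. Now (\ref{yamabe}) bounds $C_S(\omega_t)$, and $T=\infty$ by Theorem \ref{t1}. This completes the proof of Theorem \ref{t3}.

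\section{Remarks}

The dimension enters in an essential way. On a surface the Calabi energy is scale invariant, and this is what makes the blow-up limits extremal and limits the number of intervals in Proposition \ref{curv}. The results therefore do not conflict with the example in \cite{oai}.

The topology of $X$ alone would not exclude the bubbles. For instance, $\mathbb{CP}^1\times\mathbb{CP}^1$ with its anticanonical class contains Lagrangian spheres, and Eguchi-Hanson bubbles can form around them if the complex structure is allowed to degenerate. The Schwarz estimate is the step that uses the fixed complex structure and the bounded distance.

To prove Chen's conjecture for surfaces, it remains to bound the Sobolev constant along one sequence of times tending to $T$. Step 4 of Proposition \ref{nobubble} cannot do this by itself. The Taub-NUT metric is a non-flat Ricci-flat K\"ahler metric on $\mathbb{C}^2$ with cubic volume growth, and it satisfies (\ref{top}).

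\end{document}
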